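\documentclass[10pt,letterpaper,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newcommand{\E}{\mathbb{E}}
\newcommand{\br}{\mathbf{r}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\eps}{\varepsilon}
\newcommand{\done}{\hfill$\Box$\par\medskip}

\begin{document}

\title{\large\bf A single-letter condition for stabilization of a scalar linear system\\ over a discrete memoryless channel}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Sahai and Mitter showed that feedback anytime capacity decides whether an unstable scalar plant can be stabilized over a noisy channel. That capacity is defined operationally, and its value has been unknown even for the binary symmetric channel. We evaluate it for every discrete memoryless channel. The result is a single-letter exponent $E_*(\eta)$ such that the $\eta$-th moment of a plant with gain $\lambda$ can be kept bounded if $\eta\log\lambda<E_*(\eta)$ and cannot if $\eta\log\lambda>E_*(\eta)$.

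For the binary symmetric channel, $E_*(\eta)$ is the smaller of Gallager's $E_0(\eta)$ and Berlekamp's zero-rate exponent. This also determines the block-coding reliability function of that channel with feedback at all rates. On every channel $E_*(\eta)=E_0(\eta)$ for small enough $\eta$, but for each $\eta>0$ there is a symmetric channel on which $E_*(\eta)<E_0(\eta)$.
\end{abstract}

\section{Introduction}

A controller that sees an unstable plant through a noisy channel must keep up with new disturbances, and it must repair its old mistakes faster than the plant amplifies them. Sahai and Mitter \cite{SM} made these two demands precise. Up to a boundary case, the $\eta$-th moment of a scalar plant with gain $\lambda$ can be kept bounded exactly when the channel, used with feedback, can carry a stream at rate $\log\lambda$ with an error probability that decays in the delay with exponent $\eta\log\lambda$. Their theorem exchanges one operational question for another. It does not say how to tell from a transition matrix which plants can be stabilized.

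The main progress on that question is Sahai's uncertainty-focusing bound \cite{Sahai}. For output-symmetric channels it says that rate $R$ and delay exponent $\eta R$ are compatible only if $\eta R\le E_0(\eta)$, where $E_0$ is Gallager's function \cite{Gallager}. Sahai showed that the bound is attained on erasure channels and on output-symmetric channels with positive zero-error capacity. On both kinds of channel the receiver can be certain of some of what it hears. For the binary symmetric channel (BSC), achievable regions come from random tree codes \cite{SM}, from the scheme of \c{S}im\c{s}ek, Jain and Varaiya \cite{SJV}, from time-shared flow control \cite{Sahai}, and from causal posterior matching \cite{LKJ}. None of them is known to be optimal.

An older gap is closely related. For fixed-length block codes on the BSC with feedback, Berlekamp \cite{Berlekamp} found the zero-rate exponent, and a straight line joining it to the sphere-packing curve is an upper bound at low rates. The schemes of Zigangirov \cite{Zigangirov} and Burnashev \cite{Burnashev} meet the upper bound at zero rate and on a range of high rates. To our knowledge, the rates in between have remained open.

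This paper finds the feedback anytime region of every discrete memoryless channel (DMC), up to its boundary. For example, over a BSC with crossover probability $\eps$, the threshold for mean-square stabilization is
\begin{equation}\label{eq:ms}
\lambda^2=\frac{4}{\big(\eps^{1/3}+(1-\eps)^{1/3}\big)^3}.
\end{equation}
At $\eps=0.1$ this is $\lambda\approx1.170$. The random-coding condition of \cite[Theorem 5.2]{SM} reaches $1.077$, and the Shannon capacity bound is $1.445$. The general formula also closes the block-coding gap, and it shows that the uncertainty-focusing bound is not the answer for all channels.

Several ingredients are borrowed. Dividing the messages according to the posterior goes back to Horstein \cite{Horstein}, and doing so with powers of the likelihoods to Zigangirov \cite{Zigangirov} and D'yachkov \cite{Dyachkov}. The link between $E_0(\eta)$ and the norm of order $1/(1+\eta)$ of the posterior is the one in Ar\i kan's guessing inequality \cite{Arikan}. The three-message obstruction is Berlekamp's. Smoothing a maximum by entropic or quadratic penalties is a standard device in online learning. What is added here is a family of potentials that accounts for old and new bits together, and a converse showing that this family contains an optimal member.

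Section~\ref{sec:setup} defines the problem and states the main theorem. Section~\ref{sec:nec} proves necessity and Section~\ref{sec:suf} proves sufficiency. Section~\ref{sec:imp} evaluates the formula in particular cases, and Section~\ref{sec:disc} lists what is left open.

\section{Problem definition and main result}\label{sec:setup}

\subsection{The control problem and anytime reliability}

Logarithms are natural and rates are in nats. The plant is
\[
X_{t+1}=\lambda X_t+U_t+W_t,\qquad X_0=0,\quad |W_t|\le\Omega/2,\quad \lambda>1,\quad\Omega>0 .
\]
An observer reaches the controller through one use per step of a DMC $Q(b|a)$ with finite alphabets $\mathcal A$ and $\mathcal B$. As in \cite{SM}, the two may share randomness. The plant is \emph{$\eta$-stabilizable} if some observer and controller keep $\E|X_t|^\eta$ bounded uniformly in $t$ and in the disturbance sequence. The observer may see as little as the state corrupted by bounded noise, or as much as the exact state and all past channel outputs. The results are the same in all these cases.

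\begin{definition}
Let bit $S_i$ reach the encoder at time $t_i=i(\log 2)/R$. The encoder sees past channel outputs and may share randomness with the decoder. The pair $(R,\alpha)$ is \emph{achievable} if some code and constant $K$ give
\[
\Pr\big(\widehat S_1^i(t)\ne S_1^i\big)\le Ke^{-\alpha(t-t_i)}
\]
for all $i$, all $t\ge t_i$ and every bit stream. The feedback anytime capacity $C_{\rm any}(\alpha)$ is the supremum of such $R$.
\end{definition}

\begin{theorem}[{\cite[Theorems 3.3, 4.2 and 5.3]{SM}}]\label{thm:SM}
If the plant is $\eta$-stabilizable, then $(R,\eta\log\lambda)$ is achievable for every $R<\log\lambda$. If some $(R,\alpha)$ with $R>\log\lambda$ and $\alpha>\eta\log\lambda$ is achievable, then the plant is $\eta$-stabilizable.
\end{theorem}

\subsection{The exponent}

Fix $\eta>0$ and put $m=1+\eta$ and $s=1/m$. For an input distribution $P$ and $0<p\le1$, let
\[
Q_p(b|P)=\Big(\sum_aP(a)Q(b|a)^p\Big)^{1/p}.
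\]
Thus $e^{-E_0(\eta)}=\min_P\sum_bQ_s(b|P)$. For $0<\gamma\le\frac12$ and $0<r\le1$, let
\[
\chi_\gamma(r)=r+\eta\,\frac{(r-\gamma)_+}{1-\gamma},\qquad p_\gamma(r)=\frac r{\chi_\gamma(r)} .
\]
The order $p_\gamma(r)$ equals $1$ for $r\le\gamma$ and decreases to $s$ at $r=1$.

\begin{definition}
A \emph{$\gamma$-profile} is a probability vector $\br=(r_0,r_1,\dots,r_k)$ with $0\le r_0\le1-\gamma$ and $r_1,\dots,r_k>0$. Its value is
\begin{equation}\label{eq:value}
\Lambda_\gamma(\br)=\min_{P_0,\dots,P_k}\ \sum_bQ_1(b|P_0)^{r_0}\prod_{l=1}^kQ_{p_\gamma(r_l)}(b|P_l)^{r_l},
\end{equation}
where the first factor is omitted if $r_0=0$. Set
\[
\Lambda_\gamma=\sup_{\br}\Lambda_\gamma(\br),\qquad E_*(\eta)=-\log\inf_{0<\gamma\le1/2}\Lambda_\gamma .
\]
\end{definition}

The entries of a profile are the shares of several groups of messages that compete at the decoder. Group $0$ consists of messages that disagree with the decoder about old bits. The encoder answers by giving each group an input distribution. The parameter $\gamma$ measures how much credit the code takes for a leading candidate's advantage over its rivals. The profile $(0,1)$ has value $e^{-E_0(\eta)}$, so $E_*(\eta)\le E_0(\eta)$.

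\begin{lemma}\label{lem:basic}
\begin{itemize}
\item[a.] $Q_p(b|P)$ is nondecreasing in $p$. It equals $Q(b|a)$ if $P$ is the point mass at $a$.
\item[b.] In (\ref{eq:value}), $P_0$ and every $P_l$ with $\chi_\gamma(r_l)\le1$ may be taken to be point masses.
\item[c.] The supremum defining $\Lambda_\gamma$ may be restricted to $k\le1+2/\gamma$.
\item[d.] Write $\|f\|_p=(\int f^p)^{1/p}$ for $f\ge0$ on any measure space. If $0\le\tau\le1$ and $r=1-(1-\gamma)\tau$, then
\[
\|f\|_{p_\gamma(r)}^r\le\|f\|_1^{\gamma\tau}\,\|f\|_s^{1-\tau}.
\]
\end{itemize}
\end{lemma}
\emph{Proof:} Part [a] is the power mean inequality. In [b], the sum is concave in each of the named distributions. For [c], merging two entries $r_l,r_{l'}\le\gamma/2$ with $l,l'\ge1$ amounts to imposing $P_l=P_{l'}$, which cannot lower the minimum. Part [d] is H\"older's inequality, since $r=\gamma\tau+(1-\tau)$ and $\chi_\gamma(r)=\gamma\tau+m(1-\tau)$. \done

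\subsection{The main theorem}

\begin{theorem}\label{thm:main}
For every DMC and all $\eta,R>0$:
\begin{itemize}
\item[a.] If $\eta R>E_*(\eta)$, then $(R,\eta R)$ is not achievable.
\item[b.] If $\eta R<E_*(\eta)$, then $(R,\eta R)$ is achievable.
\item[c.] The plant is $\eta$-stabilizable if $\eta\log\lambda<E_*(\eta)$, and is not if $\eta\log\lambda>E_*(\eta)$.
\end{itemize}
\end{theorem}

Part [c] follows from [a], [b] and Theorem~\ref{thm:SM} by taking $R$ strictly between $\log\lambda$ and $E_*(\eta)/\eta$. The next two sections prove [a] and [b].

\section{The necessity of the condition}\label{sec:nec}

Suppose that $(R,\eta R)$ is achievable. Fix $0<\eta'<\eta$, $0<E'<\eta'R$ and $0<\epsilon<\frac12$, and put $\beta=e^{-(1-\epsilon)E'}$. We will find a $\gamma$ with $\Lambda_\gamma\le\beta$. Since $\beta$ can be taken arbitrarily close to $e^{-\eta R}$, this proves Theorem~\ref{thm:main}[a].

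The code is not assumed to have any structure. We extract a value function from it and let that function select $\gamma$.

\subsection{The value function of a code}

View the stream as a point $\xi$ of $\Xi=\{0,1\}^{\mathbb N}$ with the fair-coin measure. Let $d(\xi,\xi')=2^{-j}$, where $j$ is the length of the common prefix. For a deterministic encoder and an output history $h$, let $f_h(\xi)$ be the probability of $h$ given $\xi$, and let $w_h(S)=\int_Sf_h$. By causality, $f_h$ depends on finitely many bits. In this section a \emph{set} means a nonempty finite union of cylinders, so disjoint sets are at positive distance.

\begin{lemma}\label{lem:V}
There are a deterministic encoder, a finite function $V$ of the history, and a constant $C$ such that for every $h$,
\begin{align}
\textstyle\sum_bV(hb)&\le\beta V(h),\label{eq:V1}\\
\|f_h\|_s&\le CV(h),\label{eq:V2}\\
d(S,S')^{\eta'}\,w_h(S)^\epsilon\,w_h(S')^{1-\epsilon}&\le V(h),\label{eq:V3}
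\end{align}
the last for all disjoint sets with $w_h(S)\ge w_h(S')$.
\end{lemma}
\emph{Proof:} Let $\widehat\xi_t$ be the decoder's estimate, padded with zeros. Achievability gives $\Pr(d(\xi,\widehat\xi_t)\ge2^{-j})\le K'2^{\eta j}e^{-\eta Rt}$ for all $j$ and $t$. Summing over $j$ gives $\E\,d(\xi,\widehat\xi_t)^{\eta'}\le K''e^{-\eta'Rt}$. We can therefore fix all the randomness of the code so that $\sum_te^{E't}\,\E\,d(\xi,\widehat\xi_t)^{\eta'}$ is finite. Define
\[
c(h)=\int f_h\,d(\xi,\widehat\xi_h)^{\eta'},\qquad V_0(h)=\sum_{h'\succeq h}e^{E'(|h'|-|h|)}c(h'),\qquad V=V_0^{1-\epsilon}\,w_h(\Xi)^\epsilon ,
\]
where $h'\succeq h$ ranges over $h$ and its continuations. Since $\sum_bV_0(hb)\le e^{-E'}V_0(h)$ and $\sum_bw_{hb}(\Xi)=w_h(\Xi)$, H\"older's inequality gives (\ref{eq:V1}).

Next, $V\ge c$ because $d\le1$. H\"older's inequality gives $\|f_h\|_s\le c(h)\big(\int d(\xi,\widehat\xi_h)^{-\eta'/\eta}\big)^\eta$. The integral is a finite constant because $\eta'<\eta$. This proves (\ref{eq:V2}).

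Finally, $d$ is an ultrametric, so the open ball of radius $d(S,S')$ about $\widehat\xi_h$ misses $S$ or $S'$. Hence $V_0(h)\ge c(h)\ge d(S,S')^{\eta'}w_h(S')$, which gives (\ref{eq:V3}). \done

Call $\gamma\in[0,1]$ \emph{valid} if (\ref{eq:V3}) holds with $\gamma$ in place of $\epsilon$ and a fixed multiple of $V$ on the right. Any number below a valid one is valid. In particular,
\begin{equation}\label{eq:V4}
d(S,S')^{\eta'}\min\{w_h(S),w_h(S')\}\le V(h).
\end{equation}
Let $\gamma^*$ be the smaller of $\frac12$ and the supremum of the valid numbers. Then $\gamma^*\ge\epsilon>0$. We claim that $\Lambda_{\gamma^*}\le\beta$.

Suppose not. The value (\ref{eq:value}) is continuous in $\gamma$ and in the positive entries of $\br$. So there are a valid $\gamma<\gamma^*$ and a profile with $r_0<1-\gamma^*$ and $\Lambda:=\Lambda_\gamma(\br)>\beta$. If $r_0<\gamma^*$, we can also take $\gamma\ge r_0$. This leaves two cases:
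\[
\text{(A)}\quad r_0\le\gamma,\qquad\qquad\text{(B)}\quad\gamma^*\le r_0<1-\gamma^* .
\]

\subsection{A test function built from the profile}

Fix a history $h_0$ and disjoint sets $S,S_0$ with $w_{h_0}(S)\ge w_{h_0}(S_0)>0$. Write $d=d(S,S_0)$. Choose $\lceil\log_2k\rceil$ bits on which neither $S$ nor $f_{h_0}$ depends. Their values give disjoint sets $S_1,\dots,S_k\subseteq S$ with $w_{h_0}(S_l)\ge w_{h_0}(S)/2k$.

Let $\mu_l$ be the posterior at $h_0$ conditioned on $S_l$, and let $p_l=p_\gamma(r_l)$. For $h\succeq h_0$ and $l\ge1$, define
\begin{gather*}
N_0(h)=w_h(S_0),\qquad N_l(h)=w_{h_0}(S_l)\Big(\int(f_h/f_{h_0})^{p_l}\,d\mu_l\Big)^{1/p_l},\\
\bar N=\prod_{l\ge1}N_l^{r_l/(1-r_0)},\qquad \phi=d^{\eta'}N_0^{r_0}\bar N^{1-r_0}.
\end{gather*}
Jensen's inequality gives $N_l(h)\le w_h(S_l)$, with equality at $h_0$. Hence $\bar N(h)\le w_h(S)$. Since $f_{h_0}\le1$, we also have $N_l(h)\le C'\|f_h1_{S_l}\|_{p_l}$ with $C'$ independent of $h$.

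One more output $b$ multiplies $N_l$ by $Q_{p_l}(b|P_l)$. Here $P_l$ is the law of the next input under the measure proportional to $(f_h/f_{h_0})^{p_l}d\mu_l$. Likewise $N_0$ is multiplied by some $Q_1(b|P_0)$. Whatever the encoder does, then,
\begin{equation}\label{eq:sub}
\textstyle\sum_b\phi(hb)\ge\Lambda\,\phi(h).
\end{equation}

Call $h\succeq h_0$ \emph{live} always in case (A), and when $N_0(h)\le\bar N(h)$ in case (B).

\begin{lemma}\label{lem:dom}
There is a finite constant, which may depend on $h_0$, $S$ and $S_0$, such that $\phi\le\mathrm{const}\cdot V$ at all live histories.
\end{lemma}
\emph{Proof:} Among the indices with $r_l>0$, let $j$ maximize $w_h(S_l)$. In case (B) we can take $j\ge1$, because $h$ is live. Write $w=w_h(S_j)$, and let $w'$ be the largest weight among the other indices. Validity of $\gamma$ bounds $w^\gamma w'^{1-\gamma}$ by a constant times $V(h)$.

If $r_j\le\gamma$, then $\phi\le w^{r_j}w'^{1-r_j}\le w^\gamma w'^{1-\gamma}$. If $r_j>\gamma$, then $j\ge1$ in both cases. With $\tau=(1-r_j)/(1-\gamma)$, Lemma~\ref{lem:basic}[d] gives
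\[
\phi\le\mathrm{const}\cdot\big(w^\gamma w'^{1-\gamma}\big)^\tau\|f_h\|_s^{1-\tau},
\]
where the first factor is absent if $r_j=1$. Now apply (\ref{eq:V2}). \done

\subsection{Comparing the two functions}

In case (A), let $h_0$ be the empty history and let $S,S_0$ be the two halves of $\Xi$. Iterating (\ref{eq:V1}) and (\ref{eq:sub}) gives $\Lambda^t\phi(h_0)\le\mathrm{const}\cdot\beta^tV(h_0)$ for all $t$. This is impossible, since $\phi(h_0)>0$ and $\Lambda>\beta$.

In case (B), we show that the constant in Lemma~\ref{lem:dom} can be taken independent of $h_0,S,S_0$. Choose $0<\zeta<1$ with $\Lambda-|\mathcal B|\zeta>\beta$, and put $\zeta'=\zeta^{1/(1-r_0)}$.

Suppose that $h$ is live, $hb$ is not, and $\phi(hb)\ge\zeta\phi(h)>0$. Since $N_0(hb)\le N_0(h)$, we get
\[
w_{hb}(S)\ge\bar N(hb)\ge\zeta'\bar N(h)\ge\zeta'N_0(hb).
\]
Because $hb$ is not live, $\phi(hb)\le d^{\eta'}N_0(hb)$. By (\ref{eq:V4}), $\phi(hb)\le V(hb)/\zeta'$.

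Let $C^*$ be the least constant with $\phi\le C^*V$ at all live histories. It is finite by Lemma~\ref{lem:dom}. For live $h$, (\ref{eq:V1}) and (\ref{eq:sub}) now give
\[
\Lambda\phi(h)\le|\mathcal B|\zeta\,\phi(h)+\max\{C^*,1/\zeta'\}\,\beta V(h).
\]
By the choice of $\zeta$, this forces $C^*\le1/\zeta'$. So $\phi(h_0)\le V(h_0)/\zeta'$ if $h_0$ is live. If $h_0$ is not live, then $\phi(h_0)\le d^{\eta'}w_{h_0}(S_0)\le V(h_0)$ directly. On the other hand,
\[
\phi(h_0)\ge d^{\eta'}\big(w_{h_0}(S)/2k\big)^{1-r_0}w_{h_0}(S_0)^{r_0}.
\]
Since $h_0,S,S_0$ were arbitrary, $1-r_0$ is valid. But in case (B) we have $\gamma^*<\frac12$, so $\gamma^*$ is the supremum of the valid numbers, while $1-r_0>\gamma^*$. This contradiction proves Theorem~\ref{thm:main}[a]. \done

\section{The sufficiency of the condition}\label{sec:suf}

\subsection{Overview}

Fix $\gamma$ and $\beta$ with $\Lambda_\gamma<\beta<e^{-\eta R}$. Until Section~\ref{sec:zeros}, assume that $\rho=\min_{a,b}Q(b|a)>0$, and put $\Delta=\log(1/\rho)$. Since $E_*(\eta)>0$, there are at least two outputs and $\rho<1$. For $s\le p\le1$,
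\begin{equation}\label{eq:lip}
|\log Q_p(b|P)-\log Q_p(b|P')|\le(m/\rho)\|P-P'\|_1 .
\end{equation}
The symbols $\lesssim$ and $\asymp$ hide constants that depend only on $Q,\eta,\gamma,\beta$.

The code will work on one message symbol at a time, so we first study a single symbol with $N\ge2$ values. A \emph{state} $\bw=(w_0,w)$ consists of positive weights $w=(w_1,\dots,w_N)$ for these values and a positive weight $w_0$ that represents an error in an earlier symbol. A \emph{move} assigns inputs $a_0,\dots,a_N$. After output $b$, the state becomes $\bw^b$ with entries $w_iQ(b|a_i)$. A move \emph{contracts} a function $\Psi$ if $\sum_b\Psi(\bw^b)\le\beta\Psi(\bw)$.

Let $w_-$ be $w$ with a largest entry deleted, and define
\[
\Phi(w)=\|w\|_s^\gamma\,\|w_-\|_s^{1-\gamma},\qquad\Psi^\circ(\bw)=\max\big\{\Phi(w),\ \|w\|_1^\gamma\,w_0^{1-\gamma}\big\}.
\]
We often use $\|w_-\|_s\le\Phi(w)\le\|w\|_s$, and $\|(u,v)\|_s\le2^m\max\{\|u\|_s,\|v\|_s\}$ for concatenated vectors.

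\begin{lemma}\label{lem:level}
There is a function $\Psi\asymp\Psi^\circ$ for which every state has a contracting move.
\end{lemma}

It matters that the hidden constants do not depend on $N$. The next two subsections construct two potentials, and $\Psi$ will be a minimum of the two. Section~\ref{sec:stream} then builds the anytime code.

\subsection{A potential for a few strong candidates}

For probability vectors $r$ on $\{0,\dots,N\}$, entropy $H$, and a large constant $L$, let
\begin{gather*}
\Gamma(r)=\sum_ir_i\log w_i+mH(r)-\frac L2\|r\|_2^2,\\
F_c(\bw)=\max\{\Gamma(r):r_0\le1-\gamma,\ r_c\le\gamma\},\qquad\Psi_1=\exp\min_{1\le c\le N}F_c .
\end{gather*}
The entropy term governs the many weak candidates, which can be divided finely among the inputs. The quadratic term keeps the shares of the few strong ones nearly constant over one step.

\begin{lemma}\label{lem:one}
For suitable $L$, we have $\Psi_1\asymp\|w\|_s^\gamma\max\{w_0,\|w_-\|_s\}^{1-\gamma}$, and every state has a move that contracts $\Psi_1$.
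\end{lemma}
\emph{Proof:} Let $c$ index a largest entry of $w$, and let $r$ attain $F_c$. All entries of $r$ are positive because of the entropy term. For any other $c'\ge1$, either $r$ is feasible for $F_{c'}$, or exchanging $r_c$ and $r_{c'}$ makes it feasible without lowering $\Gamma$. Hence $\Psi_1=e^{F_c}$.

To find the size of $F_c$, drop the quadratic term and optimize over the indices other than $0$ and $c$ with their total mass $r'$ fixed. Up to a bounded error, what remains is $r_0\log w_0+r_c\log w_c+r'\log\|w_-\|_s$. Its maximum under the two constraints is
\[
\gamma\log\max\{w_c,\|w_-\|_s\}+(1-\gamma)\log\max\{w_0,\|w_-\|_s\}.
\]
This gives the first claim.

For the second, fix $0<\delta\le\gamma$. Let $\mathcal H$ consist of $0$ and the indices with $r_i\ge\delta$. Call the other indices \emph{light}, and let $r_*$ be their total mass. Given a move and an output $b$, let $\widehat P$ be the law of $a_i$ under $r$ conditioned on $i$ being light. Put $\ell_i=\log Q(b|a_i)$ and $u=\log Q_s(b|\widehat P)$, with $u=0$ if $r_*=0$.

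By first-order optimality of $r$, every feasible $v$ satisfies $\Gamma(v)\le\Gamma(r)-mD(v\|r)-\frac L2\|v-r\|_2^2$. Therefore
\[
F_c(\bw^b)-F_c(\bw)\le u+\sum_i\sup_{v_i\ge0}\Big[v_i(\ell_i-u)-m\Big(v_i\log\frac{v_i}{r_i}-v_i+r_i\Big)-\frac L2(v_i-r_i)^2\Big].
\]
Both penalties are nonnegative. For a light index, keep only the first. The supremum is then $mr_i(e^{s(\ell_i-u)}-1)$, and these terms sum to zero. For $i\in\mathcal H$, keep only the second. The supremum is then at most $r_i(\ell_i-u)+\Delta^2/2L$. Since $\Psi_1(\bw^b)\le e^{F_c(\bw^b)}$,
\begin{equation}\label{eq:step1}
\frac{\Psi_1(\bw^b)}{\Psi_1(\bw)}\le e^{(1+1/\delta)\Delta^2/2L}\,Q_s(b|\widehat P)^{r_*}\prod_{i\in\mathcal H}Q(b|a_i)^{r_i}.
\end{equation}

Suppose first that $r_c=\gamma$. Take minimizing point masses for the profile $(1-\gamma,\gamma)$. Give the second to $c$ and the first to every other index. Apart from the exponential factor, the right side of (\ref{eq:step1}) sums over $b$ to at most $\Lambda_\gamma$.

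Suppose instead that $r_c<\gamma$. Then $r_i\le r_c$ for all $i\ge1$, since otherwise moving a little mass from $i$ to $c$ would raise $\Gamma$. The numbers $r_i$ for $i\in\mathcal H$, together with $r_*$ if it is positive, form a $\gamma$-profile. Take minimizers for it, using point masses on $\mathcal H$ by Lemma~\ref{lem:basic}[b], and let $P_*$ be the one belonging to $r_*$. Assign the light indices in order, letter by letter, so that each letter $a$ receives mass within $\delta$ of $r_*P_*(a)$. Since $p_\gamma(r_*)\ge s$, (\ref{eq:lip}) and (\ref{eq:step1}) give
\[
\sum_b\frac{\Psi_1(\bw^b)}{\Psi_1(\bw)}\le\Lambda_\gamma\exp\Big(\frac{(1+1/\delta)\Delta^2}{2L}+\frac{m|\mathcal A|\delta}\rho\Big).
\]
Choose $\delta$ small and then $L$ large. \done

\subsection{A potential for protecting earlier symbols}

When $w_0$ is large, $\Psi_1$ can be much larger than $\Psi^\circ$, because it contains $\|w\|_s$ in place of $\|w\|_1$. The second potential covers this range. It interpolates between the two norms and allows candidates of different weights to use different input distributions.

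\begin{lemma}\label{lem:two}
There are a function $\Psi_2\asymp\max\{\|w\|_s,\ \|w\|_1^\gamma w_0^{1-\gamma}\}$ and a constant $K_0$, independent of $N$, such that every state with $w_0\ge K_0\Psi_2(\bw)$ has a move that contracts $\Psi_2$.
\end{lemma}
\emph{Proof:} We will choose an integer $J\ge2m$ and positive constants $\kappa,B,K_0$, in that order. For $\tau$ in the grid $\{0,J^{-2},2J^{-2},\dots,1\}$, write
\[
r(\tau)=1-(1-\gamma)\tau,\qquad\chi(\tau)=\gamma\tau+m(1-\tau),\qquad p(\tau)=r(\tau)/\chi(\tau)=p_\gamma(r(\tau)).
\]
Define
\[
G_\tau=e^{-B\tau^2}\,\|w\|_{p(\tau)}^{r(\tau)}\,w_0^{(1-\gamma)\tau},\qquad\Psi_2=\Big(\sum_\tau G_\tau^\kappa\Big)^{1/\kappa}.
\]
The terms $\tau=0,1$ and Lemma~\ref{lem:basic}[d] show that $\Psi_2$ has the stated size.

By homogeneity, assume $\Psi_2(\bw)=1$. Then $\nu_\tau=G_\tau^\kappa$ is a probability vector. Let $\pi_\tau(i)\propto w_i^{p(\tau)}$ on $\{1,\dots,N\}$, and let $\widehat P_\tau$ be the law of $a_i$ under $\pi_\tau$. Output $b$ multiplies $G_\tau$ by
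\[
g_\tau(b)=Q_{p(\tau)}(b|\widehat P_\tau)^{r(\tau)}\,Q(b|a_0)^{(1-\gamma)\tau}\in[\rho,1].
\]
Hoeffding's lemma therefore gives
\begin{equation}\label{eq:step2}
\Psi_2(\bw^b)\le e^{\kappa\Delta^2/8}\prod_\tau g_\tau(b)^{\nu_\tau}.
\end{equation}

\emph{Bins.} Number the grid points consecutively. Some residue class modulo $J$ has $\nu$-mass at most $1/J$. Cut the grid into bins of at most $J$ consecutive points by starting a new bin at each point of that class. Call $\tau$ \emph{good} if it is outside the class and $\nu_\tau\ge J^{-4}$. The points that are not good have total mass at most $2/J$.

\emph{Different bins use different candidates.} Let $\tau<\tau'$ be good points in different bins. Some grid point $\tau''=\vartheta\tau+(1-\vartheta)\tau'$ lies strictly between them. Put $\omega=\sum_i\min\{\pi_\tau(i),\pi_{\tau'}(i)\}$ and $\pi=\min\{\pi_\tau,\pi_{\tau'}\}/\omega$. For every grid point $\sigma$,
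\[
\log G_\sigma+B\sigma^2-\chi(\sigma)D(\pi\|\pi_\sigma)=r(\sigma)\sum_i\pi(i)\log w_i+\chi(\sigma)H(\pi)+(1-\gamma)\sigma\log w_0 .
\]
The right side is affine in $\sigma$. The divergence is at most $\log(1/\omega)$ at $\tau$ and $\tau'$, and is nonnegative at $\tau''$. Since $\chi\le m$,
\[
0\ge\log G_{\tau''}\ge\vartheta\log G_\tau+(1-\vartheta)\log G_{\tau'}+B(\tau''-\tau)(\tau'-\tau'')-m\log(1/\omega).
\]
Thus $\omega\le\omega_B:=\exp\{-s(BJ^{-4}-4\kappa^{-1}\log J)\}$, which tends to $0$ as $B\to\infty$.

Attach each index $i$ to the bin of a good $\tau$ that maximizes $\pi_\tau(i)$. For good $\tau$, the indices attached to bins other than that of $\tau$ then have $\pi_\tau$-mass at most $J^2\omega_B$.

\emph{Individual candidates have small mass.} From $G_1\le1$ we get $\|w\|_1\le e^{B/\gamma}w_0^{-(1-\gamma)/\gamma}$. For good $\tau<1$ we have $G_\tau\ge J^{-4/\kappa}$, so
\[
\pi_\tau(i)^{\chi(\tau)}\le\frac{\|w\|_1^{r(\tau)}\,w_0^{(1-\gamma)\tau}}{G_\tau}\le J^{4/\kappa}e^{B/\gamma}\,w_0^{-(1-\gamma)(1-\tau)/\gamma}.
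\]
Since $w_0\ge K_0$, the number $\max_i\pi_\tau(i)$ tends to $0$ as $K_0\to\infty$, uniformly in $N$ and in the state.

\emph{The move.} Define a $\gamma$-profile by $r_0=(1-\gamma)\sum_\tau\nu_\tau\tau$ and $r_l=\sum_{\tau\in\text{bin }l}\nu_\tau r(\tau)$. Let $\tau_l$ be the first point of bin $l$. Then $r_l\le r(\tau_l)$, so $p_\gamma(r_l)\ge p(\tau_l)$. Hence there are $a_0$ and distributions $P_l$ with
\begin{equation}\label{eq:choice}
\sum_bQ(b|a_0)^{r_0}\prod_lQ_{p(\tau_l)}(b|P_l)^{r_l}\le\Lambda_\gamma .
\end{equation}
For the last bin, $\chi_\gamma(r_l)\le\gamma+m/J\le1$, so its $P_l$ can be taken to be a point mass.

Draw the inputs $a_i$ independently, each from the $P_l$ of the bin to which $i$ is attached. For good $\tau$ in bin $l$,
\[
\E\|\widehat P_\tau-P_l\|_1\le2J^2\omega_B+|\mathcal A|\max_i\pi_\tau(i)^{1/2}.
\]
The last term can be omitted in the last bin, and so in particular for $\tau=1$. Given $J$ and $\kappa$, we can therefore take $B$ and then $K_0$ so large that some realization has $\|\widehat P_\tau-P_l\|_1\le1/J$ for all good $\tau$. Use that realization as the move.

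Let $\epsilon_J$ be the largest change in $\log Q_{p(\tau)}(b|P)$ when $\tau$ moves by at most $1/J$. By uniform continuity, $\epsilon_J\to0$. Compare (\ref{eq:step2}) with (\ref{eq:choice}), using (\ref{eq:lip}) at good points and the trivial bound $\Delta$ at the others:
\[
\sum_b\Psi_2(\bw^b)\le\Lambda_\gamma\exp\Big(\frac{\kappa\Delta^2}8+\frac{2\Delta}J+\epsilon_J+\frac m{\rho J}\Big).
\]
This is at most $\beta$ when $J$ is large and $\kappa$ is small. \done

\emph{Proof of Lemma~\ref{lem:level}:} If $w_0\le K_0\Psi_2$, the two size estimates give $\Psi_1\le K_1\Psi_2$ for a constant $K_1$. Put $\Psi=\min\{\Psi_1/K_1,\Psi_2\}$. Where the first term attains the minimum, use the move of Lemma~\ref{lem:one}. Elsewhere $w_0>K_0\Psi_2$, and we use the move of Lemma~\ref{lem:two}. In either case the move contracts $\Psi$.

Both potentials are $\gtrsim\Psi^\circ$. If $\max_{i\ge1}w_i\ge\|w_-\|_s$, then $\|w\|_s\le2^m\|w\|_1$, so $\Psi_1\lesssim\Psi^\circ$. Otherwise $\|w\|_s\le2^m\Phi(w)$, so $\Psi_2\lesssim\Psi^\circ$. \done

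\subsection{From one symbol to a stream}\label{sec:stream}

Every $n$ steps, collect the new bits into a symbol with $N=2^{\lceil nR/\log2\rceil}$ values, padding if necessary. Add a shared uniform mask to each symbol. The masked symbols are independent and uniform for every bit stream, so it suffices to bound the average error probability.

A \emph{node} of depth $j$ is a string $v$ of $j$ symbols. Its weight $w(v)$ is the joint probability that the stream begins with $v$ and that the outputs are those seen so far. Let $w^{(j)}$ be the vector of weights at depth $j$, and let $\Phi_j=\Phi(w^{(j)})$. Splitting every entry of a vector into $N$ parts multiplies $\|\cdot\|_s$ by at most $N^\eta$.

Divide time into epochs of $T$ steps, where $T$ divides $n$. When $D\ge1$ symbols have arrived, define
\[
\theta=2N^\eta\rho^{-2T},\qquad Y=\sum_{j=1}^D\theta^{D-j}\Phi_j .
\]
Primes denote values at the end of an epoch. During an epoch, every weight is multiplied by a number in $[\rho^T,1]$.

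\begin{lemma}\label{lem:epoch}
The encoder can act during an epoch so that $\sum Y'\le K_2\beta^TY$. The sum is over the $T$ outputs, and $K_2$ does not depend on $N$, $T$ or $D$.
\end{lemma}
\emph{Proof:} Call depth $j$ \emph{settled} if $\|w^{(j)}_-\|_s\le\rho^T\max w^{(j)}$ at the start of the epoch. Let $k$ be the first unsettled depth, or $k=D$ if all are settled. For $j<k$, the heaviest node $v_j$ carries more than half of the total weight. These nodes therefore lie on one path. Let $v=v_{k-1}$, which is the root if $k=1$.

Let $x_j$ be the $s$-norm of the weights at depth $j$ other than that of $v_j$. Form a state $\bw$ by letting $w$ be the weights of the children of $v$ and
\[
w_0^{1-\gamma}=\sum_{j<k}\theta^{k-j}x_j^{1-\gamma}.
\]
If $k=1$, start instead with $w_0>0$ so small that $\Psi^\circ(\bw)=\Phi(w)$.

Play the moves of Lemma~\ref{lem:level} for $T$ steps. The encoder sends $a_i$ if its stream passes through the $i$-th child of $v$, and sends $a_0$ if its stream does not pass through $v$. Each step multiplies every $x_j$ by $Q(b|a_0)$, so $\bw$ evolves as in that lemma. Hence $\sum\Psi^\circ(\bw')\lesssim\beta^T\Psi^\circ(\bw)$.

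At the start, $\Phi_k\ge\Phi(w)$, and $\Phi_j\ge w(v)^\gamma x_j^{1-\gamma}$ for $j<k$. Thus $Y\ge\theta^{D-k}\Psi^\circ(\bw)$. It remains to show that $Y'\lesssim\theta^{D-k}\Psi^\circ(\bw')$ for every output sequence. We treat three ranges of depth.

For $j<k$, being settled gives $x_j'\le w'(v_j)$. Applied at depth $k-1$, this shows that the total weight is at most $2w'(v)$. Therefore $\|w'^{(j)}\|_s\lesssim w'(v)=\|w'\|_1$, and
\[
\sum_{j<k}\theta^{k-j}\Phi_j'\lesssim\|w'\|_1^\gamma\,w_0'^{\,1-\gamma}\le\Psi^\circ(\bw').
\]

At depth $k$, let $o'$ be the weights of the nodes that are not children of $v$. If $\|o'\|_s\le\|w'_-\|_s$, then $\Phi_k'\lesssim\Phi(w')$. Otherwise $k>1$, and we use $\|o'\|_s\le N^\eta x'_{k-1}$ and $\|w'^{(k)}\|_s\lesssim N^\eta w'(v)$. Since $N^\eta\le\theta$,
\[
\Phi_k'\lesssim N^\eta\,w'(v)^\gamma\,x_{k-1}'^{\,1-\gamma}\le\Psi^\circ(\bw').
\]

Depths $j>k$ occur only if $k$ was unsettled. In that case $\|w'^{(k)}_-\|_s\ge\rho^{2T}\max w'^{(k)}$, so $\|w'^{(k)}\|_s\le2^m\rho^{-2T}\Phi_k'$. Also $\Phi_j'\le N^{\eta(j-k)}\|w'^{(k)}\|_s$. The choice of $\theta$ now gives $\sum_{j>k}\theta^{k-j}\Phi_j'\le2^m\Phi_k'$. \done

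\emph{Proof of Theorem~\ref{thm:main}[b] when $\rho>0$:} When a new symbol arrives, $Y$ becomes $\theta Y+\Phi_{D+1}$, and
\[
\Phi_{D+1}\le N^\eta\|w^{(D)}\|_s\le2^m\theta\big(\Phi_D+w(\text{root})\big).
\]
Let $\bar Y_D$ be the sum of $Y$ over all histories just after the $D$-th arrival. The root weights sum to one, so
\[
\bar Y_{D+1}\le(1+2^m)\,\theta\,(K_2\beta^T)^{n/T}\,\bar Y_D+2^m\theta .
\]
Choose $T$ with $K_2\beta^T<e^{-\eta RT}$. Since $\theta\le2^m\rho^{-2T}e^{\eta Rn}$, the coefficient of $\bar Y_D$ is below one when $n$ is a large multiple of $T$. Then $\sup_D\bar Y_D<\infty$.

After the $D$-th arrival, the decoder reads symbol $j$ from the heaviest node at depth $j$. The probability that this node is wrong is the sum over histories of $\|w^{(j)}_-\|_1\le\Phi_j$, which is at most $\theta^{j-D}\bar Y_D$. We have $\theta\ge e^{\eta Rn}$. A union bound over the first $j$ symbols therefore gives error probability at most a constant times $e^{-\eta Rn(D-j)}$. Rounding arrival and decoding times to multiples of $n$ changes only the constant. \done

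\subsection{Channels with zero entries}\label{sec:zeros}

Let $Q^\epsilon=(1-\epsilon)Q+\epsilon/|\mathcal B|$. The two ends can simulate $Q^\epsilon$ from $Q$ with their shared randomness. It therefore suffices to show that $\limsup_{\epsilon\to0}\Lambda_\gamma(Q^\epsilon)\le\Lambda_\gamma(Q)$.

Take nearly maximizing profiles along a sequence $\epsilon\to0$. By Lemma~\ref{lem:basic}[c], we may assume that they have a fixed length and converge. Deleting the entries $r_l$, $l\ge1$, that tend to zero leaves a $\gamma$-profile in the limit. Use its minimizers for $Q$ along the whole sequence. The factors of (\ref{eq:value}) whose exponents have positive limits converge, and the other factors are at most one. This proves the inequality and completes the proof of Theorem~\ref{thm:main}. \done

\section{Implications}\label{sec:imp}

\subsection{The binary symmetric channel}

Let $0<\eps<\frac12$ and $\bar\eps=1-\eps$, and put
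\[
z=\eps^{1/3}\bar\eps^{\,2/3}+\eps^{2/3}\bar\eps^{\,1/3}.
\]
Berlekamp's zero-rate exponent is $\log(1/z)$.

\begin{theorem}\label{thm:bsc}
For the BSC and every $\eta>0$,
\[
e^{-E_*(\eta)}=\max\big\{2^{-\eta}(\eps^s+\bar\eps^{\,s})^{1+\eta},\ z\big\}=\max\{e^{-E_0(\eta)},z\}.
\]
Consequently, for $0<\alpha<\log(1/z)$ we have $C_{\rm any}(\alpha)=\alpha/\eta$, where $\eta$ solves $E_0(\eta)=\alpha$. For $\alpha>\log(1/z)$ we have $C_{\rm any}(\alpha)=0$.
\end{theorem}
\emph{Proof:} Use letters $\pm1$ and write $Q(b|a)=\sqrt{\eps\bar\eps}\,e^{hab}$ with $h=\frac12\log(\bar\eps/\eps)$. Then $e^{-E_0(\eta)}=2\sqrt{\eps\bar\eps}\cosh(sh)^{1/s}$. Giving opposite point masses to total shares $\vartheta$ and $1-\vartheta$ makes the sum in (\ref{eq:value}) equal to $2\sqrt{\eps\bar\eps}\cosh((1-2\vartheta)h)$. This is at most $z$ exactly when $\frac13\le\vartheta\le\frac23$.

For $\gamma<\frac13$, the profile $(1-\gamma,\gamma)$ has value above $z$. For $\gamma\ge\frac13$, the profile $(\frac13,\frac13,\frac13)$ has value $z$. Together with $E_*\le E_0$, this gives one inequality.

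For the other, take $\gamma=\frac12$. If all entries of a profile are at most $\frac23$, they can be split into two groups with totals in $[\frac13,\frac23]$, so the value is at most $z$.

Otherwise some $r=r_l$ with $l\ge1$ exceeds $\frac23$. Put $\chi=r+\eta(2r-1)$, $p=r/\chi$, $q=(1-r)/\chi$ and $u=p-q$. Then $0<u\le s$ and $u+2q=1/\chi$. Give the input $-1$ to every other entry, and give $P_l$ the mean $\tanh(qh)/\tanh(ph)$. Each of the two terms in (\ref{eq:value}) then equals $\sqrt{\eps\bar\eps}\,(\cosh(ph)/\cosh(qh))^\chi$. Concavity of $\tanh$ gives $x\tanh x\le2\log\cosh x$, so
\begin{align*}
\log\frac{\cosh(ph)}{\cosh(qh)}&=\log\cosh(uh)+\log\big(1+\tanh(qh)\tanh(uh)\big)\\
&\le\Big(1+\frac{2q}u\Big)\log\cosh(uh)=\frac{\log\cosh(uh)}{\chi u}\le\frac{\log\cosh(sh)}{\chi s}.
\end{align*}
The value is therefore at most $e^{-E_0(\eta)}$. The formula for $C_{\rm any}$ follows from Theorem~\ref{thm:main}, since $E_0$ is continuous and strictly increasing. \done

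Let $\eta^*$ solve $E_0(\eta^*)=\log(1/z)$. Since $x^{-2}\log\cosh x$ decreases, $9\log\cosh(h/9)\ge\log\cosh(h/3)$, and so $\eta^*\ge8$. On every BSC, then, the uncertainty-focusing bound is exact for all moments up to the eighth. The case $\eta=2$ is (\ref{eq:ms}). At $\alpha=\log(1/z)$ the anytime capacity jumps from a positive value to zero.

\subsection{Block codes with feedback}

Let $P_e(n,R)$ be the least average error probability of a length-$n$ feedback code with $\lceil e^{nR}\rceil$ messages, and let $C$ be the Shannon capacity.

\begin{corollary}
For the BSC and $0<R<C$,
\[
\lim_{n\to\infty}-\frac1n\log P_e(n,R)=\max_{0\le\eta\le\eta^*}\,[E_0(\eta)-\eta R].
\]
\end{corollary}
\emph{Proof:} Let $0<\eta\le\eta^*$ and $R<R'<E_0(\eta)/\eta$. Send the message as the beginning of a stream with parameters $(R',\eta R')$ and decode at time $n$. The error exponent is at least $\eta(R'-R)$. This proves achievability.

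The converse is the classical straight-line bound \cite{Berlekamp,SGB}, and we include a proof. Below, $w_{(1)}\ge w_{(2)}\ge\cdots$ are the ordered weights of the messages.

First take three messages of weight one. Their geometric mean $g$ satisfies $\sum_bg^b\ge zg$ at every step. Write $w_{(1)}/w_{(2)}=(\bar\eps/\eps)^\ell$ and $\tilde\eps=\eps^{2/3}\bar\eps^{\,1/3}/z$. Stop the first time that $\ell\ge(1-2\tilde\eps)u$, where $u$ is the number of steps remaining. This happens by time $n$, and the overshoot is bounded.

No strategy separates the two leaders better than opposite repetition codes, from which any other strategy can be simulated. With those codes, each continuation that agrees with the leader in exactly $j=\lfloor\tilde\eps u\rfloor$ places leaves the two weights within a constant factor. The error weight is thus at least a constant times
\[
w_{(1)}^{1/3}w_{(2)}^{2/3}\,z^u\binom uj\tilde\eps^{\,j}(1-\tilde\eps)^{u-j}\ \ge\ \mathrm{const}\cdot\frac{g\,z^u}{n+1}.
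\]
Summing over the stopped histories, three messages incur error weight at least $\mathrm{const}\cdot z^n/(n+1)$.

Now take $M=\lceil e^{nR}\rceil$ messages and $R\le R_1<C$, and let $n_1=\lfloor nR/R_1\rfloor$. Let $j$ be least with $M\binom{n_1}j\ge4\cdot2^{n_1}$. Even with feedback, each message has $\binom{n_1}j$ output sequences with exactly $j$ errors. In at least half of all these message--output pairs, the message is outside the two most likely. So after $n_1$ steps, the sum over histories of $\sum_{i\ge3}w_{(i)}$ is at least $e^{-n_1E_{sp}(R_1)-o(n)}$, where $E_{sp}(R_1)=\max_{\eta\ge0}[E_0(\eta)-\eta R_1]$.

Group the messages into triples by rank and apply the three-message bound to the remaining steps. Since $\sum_iw_{(3i)}\ge\frac13\sum_{i\ge3}w_{(i)}$, the error exponent is at most
\[
(R/R_1)\,E_{sp}(R_1)+(1-R/R_1)\log(1/z).
\]
The choice $R_1=\max\{R,E_0'(\eta^*)\}$ gives the stated value. \done

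\subsection{When Gallager's function is the answer}

If two inputs have disjoint sets of possible outputs, every profile with two positive entries has value zero. Then $E_*=E_0$, which recovers the result of \cite{Sahai} for positive zero-error capacity without a symmetry assumption. For small moments, the same conclusion holds on any channel. Define
\[
B_Q=-\log\max_P\min_a\sum_b\sqrt{Q_1(b|P)\,Q(b|a)} .
\]
By compactness, $B_Q>0$ whenever $C>0$.

\begin{corollary}
For every DMC with $C>0$, we have $E_*(\eta)=E_0(\eta)$ whenever $\eta\le\min\{1,B_Q/C\}$.
\end{corollary}
\emph{Proof:} Take $\gamma=\frac12$ and let $P$ attain $E_0(\eta)$. If all entries of a profile are at most $\frac12$, and hence at most $s$, give them point masses drawn independently from $P$. The expected sum is $\sum_b\prod_lQ_{r_l}(b|P)^{r_l}\le e^{-E_0(\eta)}$.

If some entry $r$ exceeds $\frac12$, give it $P$ and give all the others the best common input $a$. By Lemma~\ref{lem:basic}[d] and H\"older's inequality, the sum is at most
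\[
\sum_bQ_s(b|P)^{2r-1}\big(Q_1(b|P)\,Q(b|a)\big)^{1-r}\le e^{-(2r-1)E_0(\eta)-(2-2r)B_Q}.
\]
Finally, $E_0(\eta)\le\eta C\le B_Q$. \done

\subsection{When it is not}

The range of $\eta$ in the last corollary must depend on the channel.

\begin{corollary}
For every $\eta>0$ there is a symmetric DMC with $E_*(\eta)<E_0(\eta)$.
\end{corollary}
\emph{Proof:} Let $\vartheta_\eta\in(0,\frac12)$ solve $1/\vartheta=1/\eta+1/(1-\vartheta)$. Then $\vartheta_\eta<\eta s$. Put $Z(\vartheta)=\min_{a,a'}\sum_bQ(b|a)^{1-\vartheta}Q(b|a')^\vartheta$.

If $\gamma\le\vartheta_\eta$, the profile $(1-\gamma,\gamma)$ has value $Z(\gamma)$. If $\gamma>\vartheta_\eta$, let $\vartheta=(1/\eta+1/(1-\gamma))^{-1}$, which is below $\vartheta_\eta$. Then $\chi_\gamma(1-\vartheta)=1$, so by Lemma~\ref{lem:basic}[b] the profile $(\vartheta,1-\vartheta)$ has value $Z(\vartheta)$. On every channel, therefore,
\[
e^{-E_*(\eta)}\ge\inf_{0<\vartheta\le\vartheta_\eta}Z(\vartheta).
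\]
Take the channel on $n+1$ letters that is correct with probability $\frac12$ and otherwise outputs a uniformly chosen wrong letter. Direct calculation gives $Z(\vartheta)\ge\frac12(1+n^{-\vartheta})$. The uniform input gives $e^{-E_0(\eta)}\le\frac12(1+n^{-\eta s})^{1+\eta}$. Since $\vartheta_\eta<\eta s$, the inequality $E_*(\eta)<E_0(\eta)$ holds for large $n$. \done

\section{Discussion}\label{sec:disc}

The formula for $E_*$ contains three different obstacles to stabilization. The channel may fail to resolve a large population of candidates, which is the obstacle measured by $E_0$. It may fail to separate a few persistent candidates, as with three messages on the BSC. Or it may be unable to defend old bits while delivering new ones, as in the last example.

Some questions are not settled here. As in \cite{SM}, the case of equality $\eta\log\lambda=E_*(\eta)$ is left open, and the disturbance is assumed bounded. The code uses shared randomness to pass from random to arbitrary streams and to handle zero entries, and no attempt has been made to limit its computation. For channels other than the BSC, Theorem~\ref{thm:main} gives the block-coding exponent $\sup_\eta[E_*(\eta)-\eta R]$ with feedback by the same argument as above, but we do not know whether this is always optimal.

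\end{document}
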